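\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cp}{\mathtt{cap}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\T}{\mathcal T}
\newcommand{\En}{\mathcal E}
\newcommand{\F}{\mathscr F}
\newcommand{\wcv}{\xrightarrow{\rm (law)}}

\title{Fluctuations of the capacity of the range of a critical branching random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R_n$ be the range of a random walk on $\Z^d$ indexed by a critical Galton--Watson tree with $n$ vertices. For bounded symmetric displacements and an offspring law with all moments, we find the limit law of the centered capacity of $R_n$ in every dimension $d\ge6$. The fluctuations are Gaussian of order $\sqrt n$ for $d\ge9$ and of order $\sqrt{n\log n}$ for $d=8$. They are non-Gaussian of order $n^{3/4}$ for $d=7$ and of order $n/(\log n)^2$ for $d=6$. In the last two cases the limit is given by a renormalized Newtonian energy of the integrated super-Brownian excursion. The main tool is a martingale obtained by integrating hitting probabilities of the branching random walk against the intensity of random interlacements.
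\end{abstract}

\section{Introduction}

Let $\T$ be a Galton--Watson tree with offspring law $(p_i)_{i\ge0}$ and let $\theta$ be a probability distribution on $\Z^d$. Give the edges of $\T$ independent displacements of law $\theta$, place the root at the origin, and call $V(v)$ the resulting position of the vertex $v$. The process $V$ is a branching random walk (BRW). Its range is $R:=\{V(v):v\in\T\}$. We write $N:=\#\T$, $\PP_n:=\PP(\cdot\,|\,N=n)$, and $R_n$ for the range under $\PP_n$. Only those $n$ with $\PP(N=n)>0$ are considered.

For a finite set $A\subset\Z^d$ and $x\in A$, let $e_A(x)$ be the probability that a simple random walk (SRW) started at $x$ never returns to $A$. Set $e_A=0$ outside $A$. The capacity of $A$ is $\cp(A):=\sum_xe_A(x)$. For a critical tree, and under suitable moment assumptions, the first order of $\cp(R_n)$ is known:
\[
\begin{cases}
n^{-1}\cp(R_n)\to\mu>0\ \text{ in probability},& d\ge7,\\
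n^{-1}\log n\ \cp(R_n)\to c>0\ \text{ in probability},& d=6,\\
n^{-(d-2)/4}\cp(R_n)\ \text{ converges in law},& d=3,4,5.
\end{cases}
\]
The first two lines are due to Bai and Wan \cite{BW}. The third is due to Bai and Hu \cite{BH22}, whose limit is $1/d$ times the Newtonian capacity of the support of the integrated super-Brownian excursion (ISE). So a non-degenerate limit law is available only for $d\le5$.

For the range of a SRW, the limit law of the capacity is known in every transient dimension. See Chang \cite{Chang} for $d=3$, Asselah, Schapira and Sousi \cite{ASS19,ASS18} for $d=4$ and $d\ge6$, and Schapira \cite{Sch} for $d=5$. The last three works cut the walk into independent pieces along its time axis, which is not possible for a BRW. The closest result for BRW that we know is in Bai and Hu \cite{BH25}. It concerns the number of new sites visited by a SRW indexed by an infinite geometric tree, and gives a linear variance for $d>8$ and a central limit theorem for $d>16$. The capacity is mentioned there as a further problem.

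In this paper we determine the limit law of $\cp(R_n)$ in all the remaining dimensions $d\ge6$. We assume throughout that
\begin{gather}
\text{$\theta$ is symmetric, and its support is finite and generates $\Z^d$,}\label{h1}\\
\sum_i ip_i=1,\qquad \sigma^2:=\sum_i i^2p_i-1>0,\qquad \sum_i i^kp_i<\infty\ \text{ for all }k.\label{h2}
\end{gather}
Let $\Sigma$ be the covariance matrix of $\theta$, let $\zeta$ be a centered Gaussian vector with covariance $\Sigma$, and let $q_t$ be the density of $\sqrt t\,\zeta$. Put
\[
g(x):=\frac{\Gamma(d/2-1)}{2\pi^{d/2}}|x|^{2-d},\qquad g_\Sigma:=\int_0^\infty q_t\,dt,\qquad a:=\E\, g(\zeta).
\]
By the convergence of discrete snakes \cite{JM,Mar}, under $\PP_n$ the variables $n^{-1/4}\max_v|V(v)|$ are tight and
\begin{equation}\label{ise}
\frac1n\sum_{v\in\T}\delta_{n^{-1/4}V(v)}\wcv\mathcal I ,
\end{equation}
where $\mathcal I$ is the ISE rescaled by $(2/\sigma)^{1/2}\Sigma^{1/2}$. For $d\in\{6,7\}$, we define its renormalized energy by
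\begin{equation}\label{gamma}
\gamma_d:=\lim_{\delta\to0}\Big[\iint g*q_\delta(x-y)\,\mathcal I(dx)\mathcal I(dy)-c_d(\delta)\Big],
\end{equation}
where $c_6(\delta):=\sigma^2a\log\frac1\delta$ and $c_7(\delta):=\frac43\sigma^2a\,\delta^{-1/2}$. The limit exists by Theorem \ref{t2} below. Our main result is the following.

\begin{theorem}\label{t1}
Assume \eqref{h1} and \eqref{h2}. For $d\ge7$ there is a constant $\mu>0$, and for $d\ge8$ a constant $s_d\in(0,\infty)$, such that as $n\to\infty$,
\begin{align*}
\frac{\cp(R_n)-\mu n}{\sqrt n}&\wcv\mathsf N(0,s_d^2),&&d\ge9,\\
\frac{\cp(R_n)-\mu n}{\sqrt{n\log n}}&\wcv\mathsf N(0,s_8^2),&&d=8,\\
\frac{\cp(R_n)-\mu n}{n^{3/4}}&\wcv-7\mu^2\,\gamma_7,&&d=7,\\
\frac{(\log n)^2}{n}\big(\cp(R_n)-\E\,\cp(R_n)\big)&\wcv-\frac{2}{3\sigma^4a^2}\,(\gamma_6-\E\gamma_6),&&d=6.
\end{align*}
The variables $\gamma_6$ and $\gamma_7$ are neither constant nor Gaussian.
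\end{theorem}

\begin{remark}
(i) If $R^{(1)},R^{(2)},\dots$ are the ranges of the subtrees rooted at the children of the root of the unconditioned tree, then $\mu=\E[\cp(R)-\sum_i\cp(R^{(i)})]$.

(ii) The constant $s_8$ is given in \eqref{s8}. When $\Sigma=\vartheta\,\mathrm{Id}$, it is
\[
s_8^2=\frac{17\,\sigma^6\mu^4}{864\,\pi^8\vartheta^6}.
\]

(iii) Our moment assumptions are stronger than those of \cite{BW,BH22}, and we have not tried to optimize them. They cover nearest-neighbour walks indexed by uniform plane, binary or labelled trees.

(iv) A transition with an $n\log n$ variance at the threshold is known for sums of powers of subtree sizes, see Fill and Janson \cite{FJ} and Fill, Janson and Wagner \cite{FJW}.
\end{remark}

In dimensions $6$ and $7$ we compare the capacity with the energy
\[
\En:=\sum_{v,v'\in\T}G(V(v)-V(v')),
\]
where $G$ is the Green function of SRW. The next result plays the role that Varadhan's renormalization has in Le Gall's theorem on the range of a planar walk \cite{LG}.

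\begin{theorem}\label{t2}
Assume \eqref{h1} and \eqref{h2}, and let $d\in\{6,7\}$. The limit \eqref{gamma} exists in $L^1$. There are constants $\mathfrak e_n$ such that, under $\PP_n$, the variables $n^{-(10-d)/4}(\En-\mathfrak e_n)$ are uniformly integrable and converge in law to $d\gamma_d$. Moreover, there are $c,C>0$ such that for all large integers $k$,
\begin{equation}\label{tail}
\PP\big(\gamma_d\ge c\,k^{(d-2)/4}\big)\ge k^{-Ck}.
\end{equation}
\end{theorem}

Here is an outline of the proof of Theorem \ref{t1}. The capacity of a set is the measure of the trajectories that hit it, for Sznitman's interlacement intensity \cite{Szn}. For a fixed trajectory, the conditional probability that the BRW avoids it is a classical multiplicative martingale along the depth-first exploration. After integration and removal of a divergent term, this writes $\cp(R)-\mu N$ \emph{exactly} as a sum of martingale differences when $d\ge7$. For $d\ge9$ these differences are nearly local. For $d=7,8$, a second martingale argument shows that they are nearly linear in the past of the exploration (Proposition \ref{key}). An entropy estimate carries the martingale bounds over to $\PP_n$. In dimension $6$ we argue differently: the potential of the occupation measure is nearly constant on the range, and the maximum principle does the rest.

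Several ingredients have precedents. The identity \eqref{ito} is a discrete form of the stochastic integral representations of self-intersection local times of superprocesses \cite{Dyn,AL}. The last step of Lemma \ref{clt} is the classical method for conditioned sums, used for trees by Janson \cite{Jan}. The infinite spine is that of \cite{LGL,BW}, and the use of the energy to estimate the capacity of a range goes back to Jain and Orey \cite{JO}.

\medskip
The paper is organized as follows.

$\bullet$ Section \ref{s2} contains estimates on Green functions and on the exploration of the tree.

$\bullet$ Section \ref{s3} proves Theorem \ref{t2}.

$\bullet$ Section \ref{s4} proves Theorem \ref{t1}, admitting Proposition \ref{key}.

$\bullet$ Section \ref{s5} proves Proposition \ref{key}.

\medskip
From now on $d\ge6$. The constants $c,C$, and those implied by $\lesssim$, may depend on $d$, $\theta$, $(p_i)$ and on the order of the moment considered. We write $\jp x:=1+|x|$ and $(f,h):=\sum_xf(x)h(x)$. Measures on $\Z^d$ are identified with functions, and $Gf:=G*f$.

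\section{Preliminaries}\label{s2}

\subsection{Green functions and capacity}

Let $Pf:=\theta*f$ and $L:=\mathrm{Id}-P$, and let $G_\theta$ be the Green function of the $\theta$-walk. Put $G_2:=G*G_\theta$ and, for $d\ge7$, $G_3:=G_2*G_\theta$. Thus $LG_2=G$ and $LG_3=G_2$. We use freely that $\jp\cdot^{-b}*\jp\cdot^{-b'}$ is $O(\jp\cdot^{d-b-b'})$ if $b,b'<d<b+b'$, and is $O(\jp\cdot^{-b'})$ if $b>d$ and $b\ge b'$.

By \cite[Theorem 4.3.1]{LL}, $G=dg+O(|x|^{1-d})$ and $G_\theta=g_\Sigma+O(|x|^{1-d})$. Comparing sums with integrals gives
\begin{equation}\label{green}
G_2=d\,g*g_\Sigma+O(|x|^{3-d}),\qquad G_3=d\,g*g_\Sigma*g_\Sigma+O(|x|^{5-d}).
\end{equation}
The main terms are smooth away from $0$ and homogeneous of degrees $4-d$ and $6-d$. The central limit theorem and the Gaussian upper bound on the transition probabilities give
\begin{equation}\label{heat}
P^tG(x)\lesssim(t+\jp x^2)^{1-d/2},\qquad \lim_{t\to\infty}\sup_x\big|t^{d/2-1}P^tG(x)-d\,g*q_1(x/\sqrt t)\big|=0.
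\end{equation}
Recall that $Ge_A(x)$ is the probability that a SRW from $x$ visits $A$.

\begin{fact}[Sznitman \cite{Szn}]
There is a translation invariant $\sigma$-finite measure $Q$ on doubly infinite transient paths modulo time shift with the following property. For finite $A$, on the paths that visit $A$, the first entrance point in $A$ is distributed according to $e_A$, and the path after that time is a SRW.
\end{fact}

We denote by $\Gamma$ the set of sites visited by the path. For finite sets $A,B$, the Fact gives
\begin{gather}
Q(\Gamma\cap A\ne\emptyset)=\cp(A),\qquad Q(\text{$A$ is visited, and then $B$})=(e_A,Ge_B),\label{Q1}\\
Q(\text{$x_1,\dots,x_k$ are visited in this order})\le\prod_{i<k}G(x_{i+1}-x_i).\label{Q2}
\end{gather}
Here successive visits are allowed to take place at the same time.

\subsection{The exploration and the conditioning on the size}

Let $\omega_k=(\xi_k;X_{k,1},\dots,X_{k,\xi_k})$, $k\in\Z$, be i.i.d.\ \emph{marks}, each made of an offspring number and of the displacements of the children. We build the BRW from $\omega_1,\omega_2,\dots$ in depth-first order. The $k$-th vertex $v_k$ is at $V_k$, and its children are at $V_k+X_{k,i}$. Let $\F_k:=\sigma(\omega_1,\dots,\omega_k)$ and $W_k:=\sum_{t\le k}(\xi_t-1)$.

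After $k\le N$ steps, $v_1,\dots,v_k$ are \emph{explored}, and their unexplored children are \emph{pending}. Let $O_k$ and $Y_k$ be the occupation measures of the explored and of the pending vertices, with $Y_0:=\delta_0$. The measures
\[
D_k:=\sum_{i\le\xi_k}\delta_{V_k+X_{k,i}}-\theta(\cdot-V_k)
\]
are martingale differences of total mass $\xi_k-1$. By induction,
\begin{equation}\label{M}
M_k:=\delta_0+\sum_{t\le k}D_t=Y_k+LO_k.
\end{equation}

The \emph{history} of $v_k$ is the configuration described by $\omega_1,\dots,\omega_{k-1}$, translated so that $v_k$ is at the origin. It determines $k$. Let $\ell$ be the height of $v_k$. Its $i$-th ancestor is called $\varnothing_i$ and has position $S_i$, with $\varnothing_0=v_k$. The ancestors form the \emph{spine}. For $1\le i\le\ell$, \emph{level} $i$ consists of $\varnothing_i$, of its children to the left and to the right of $\varnothing_{i-1}$, and of the subtrees of the left children. The right children are pending.

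Define a law $\PP^\ell$ on histories with $\ell\le\infty$ levels as follows. Each $\varnothing_i$, $i\ge1$, independently has $m$ left and $m'$ right children with probability $p_{m+m'+1}$. Both numbers have mean $\sigma^2/2$ and all moments. The left children carry independent copies of $\T$, and all edges carry independent displacements, so that $(S_i)$ is a $\theta$-walk. We add an independent \emph{current mark} $\omega=(\xi;X_1,\dots,X_\xi)$. We realize $\PP^\ell$ as the first $\ell$ levels of $\PP^\infty$. Its $L^p$ norm is $\|\cdot\|_{p,\ell}$, and $O_*(b)$ denotes a variable whose $L^p$ norm is $\lesssim b$ for every finite $p$.

The $\PP^\ell$-probability of a history is the product of the probabilities of its marks. So if $F\ge0$ is a function of the history and of the current mark, and $F_k$ is its value at $v_k$, then
\begin{equation}\label{mto}
\E\sum_{k\le N}F_k=\sum_{\ell\ge0}\E^\ell F.
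\end{equation}
For the same reason, the i.i.d.\ marks read backwards from any fixed time spell out the levels of a sample of $\PP^\infty$. The levels end at the weak ascending ladder times of the reversed walk $W$.

Let $f_w(t)$ be the probability that $w$ independent copies of $\T$ have total size $t$. By \cite[Section 2]{ADJ}, $\PP(N=n)\asymp n^{-3/2}$ and $f_w(t)\lesssim wt^{-3/2}e^{-cw^2/t}$ for $w,t\ge1$. In particular,
\begin{equation}\label{f}
f_w(t)\lesssim\min\{(1+w)^{-2},(1+t)^{-1}\},\qquad w,t\ge0.
\end{equation}
We also need the following consequence of the cycle lemma and of the local limit theorem.

\begin{fact}\label{cyc}
A rotation invariant function of $(\omega_1,\dots,\omega_n)$ has the same law under $\PP_n$ as under the bridge law $\PP(\cdot\,|\,W_n=-1)$. Under the bridge law, any $(1-\varepsilon)n$ cyclically consecutive marks have a density at most $C\varepsilon^{-1/2}$ with respect to i.i.d.\ marks.
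\end{fact}

For a small enough constant $c>0$, set $w_{n,\ell}:=n^{-1/4}(1+\ell)^{-1/2}e^{-c\ell^2/n}$. These weights have bounded sum over $\ell$, and they are concentrated on $\ell\asymp\sqrt n$.

\begin{lemma}\label{typ}
For $F$ as in \eqref{mto},
\[
\frac1n\E_n\sum_{k\le n}F_k\lesssim\sum_\ell w_{n,\ell}\|F1_{\{k\le n\}}\|_{2,\ell}.
\]
\end{lemma}

\begin{proof}
Let $n_-$ and $n_+$ be the total numbers of left and right children of the spine. By \eqref{mto}, the left-hand side equals $\sum_{\ell<n}\E^\ell[F\varrho]$, where
\[
\varrho:=\frac{f_{n_++\xi}(n-k)}{n\PP(N=n)}1_{\{k\le n\}}\lesssim\frac{\sqrt n}{(1+n_+)^2}.
\]
Given $n_\pm$, the mean of $\varrho$ is $f_{n_-+n_++1}(n-\ell)/(n\PP(N=n))$. This is $\lesssim n^{-1}(1+n_-+n_+)e^{-cn_+^2/n}$ if $\ell\le n/2$, and $\lesssim\sqrt n\,e^{-cn_+^2/n}$ if $n/2<\ell<n$. Since $\PP^\ell(n_+<c\ell)\le e^{-c\ell}$, we get $\E^\ell\varrho^2\lesssim w_{n,\ell}^2$. The Cauchy--Schwarz inequality concludes.
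\end{proof}

\begin{lemma}\label{transfer}
Let $\Delta$ be a function of the history and of the current mark, with conditional mean zero given the history. Then
\[
\E_n\Big|\sum_{k\le n}\Delta_k\Big|\lesssim\sqrt n\,B,\qquad\text{where }B^4:=\sum_\ell w_{n,\ell}\|\Delta1_{\{k\le n\}}\|_{8,\ell}^4.
\]
\end{lemma}

\begin{proof}
Let $\eta_k:=\E[\Delta_k^2|\F_{k-1}]$ and $d_k:=\E_n[\Delta_k|\F_{k-1}]$. Lemma \ref{typ} gives $\sum_k\E_n[\Delta_k^4+\eta_k^2]\lesssim nB^4$. In particular the $\PP_n$-martingale $\sum(\Delta_k-d_k)$ has $L^2$ norm $\lesssim\sqrt nB$. It remains to bound the drift.

Put $h_k:=\PP(N=n|\F_k)$ and $\rho_k:=h_k/h_{k-1}$. Then $d_k=\E[\Delta_k(\sqrt{\rho_k}+1)(\sqrt{\rho_k}-1)|\F_{k-1}]$. The squared Hellinger distance is at most the relative entropy, so
\[
d_k^2\le2\big(\eta_k+\E_n[\Delta_k^2|\F_{k-1}]\big)\,\E_n[\log\rho_k|\F_{k-1}].
\]
The last factor is nonnegative and telescopes. For $0\le m\le n/2$, we have $h_{n-m}\lesssim(m+1)^{-1}$ by \eqref{f}, and $\E_n[1/h_m]\le\PP(N>m)/\PP(N=n)\lesssim n^{3/2}(m+1)^{-1/2}$. By Jensen's inequality,
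\[
\sum_{m<k\le n-m}\E_n\log\rho_k=\E_n\log\frac{h_{n-m}}{h_m}\lesssim1+\log\frac n{m+1}.
\]
Let $I_j$ be the set of $k$ with $2^j\le\min(k,n+1-k)<2^{j+1}$. Using the Cauchy--Schwarz inequality twice,
\[
\E_n\sum_{k\in I_j}|d_k|\lesssim\big(1+\log(n2^{-j})\big)^{1/2}\,2^{j/4}\,(nB^4)^{1/4}.
\]
The sum over $j$ is $\lesssim\sqrt nB$.
\end{proof}

\begin{lemma}\label{clt}
Let $j:=\lfloor\sqrt n/\log n\rfloor$. For each $n$, let $\Delta$ and $\Delta'$ be as in Lemma \ref{transfer}, with $\Delta'$ depending only on the first $j$ levels and on the current mark. Suppose that

(a) $\|\Delta'\|_{16,\infty}\lesssim1$ and $\|\Delta1_{\{k\le n\}}\|_{16,\ell}\lesssim1+|\log((1+\ell)/\sqrt n)|$;

(b) for each $\varepsilon>0$, $\|(\Delta-\Delta')1_{\{k\le n\}}\|_{8,\ell}\to0$ uniformly in $\varepsilon\le\ell/\sqrt n\le1/\varepsilon$;

(c) $\E^\infty[\Delta'^2]\to s^2$ and $\E^\infty[\Delta'(\xi-1)]\to0$.

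\noindent Then $n^{-1/2}\sum_{k\le n}\Delta_k\wcv\mathsf N(0,s^2)$ under $\PP_n$.
\end{lemma}

\begin{proof}
Let $r:=\lfloor n/\log n\rfloor$ and let $\tau_j$ be the number of explored vertices in the first $j$ levels. Since $\E\min(N,r)\lesssim\sqrt r$,
\begin{equation}\label{tau}
\PP^\infty(\tau_j>r)\lesssim j/\sqrt r,
\end{equation}
which tends to $0$. The variable $\Delta'1_{\{\tau_j\le r\}}$ is a function of the current mark and of the $r$ preceding marks. Let $\Delta''_k$ be this function evaluated at $(\omega_{k-r},\dots,\omega_k)$; it vanishes if these marks contain fewer than $j$ levels. For $\ell\ge\varepsilon\sqrt n$ we have $\PP^\ell(k\le r)\to0$, because there are of order $\ell\gg\sqrt r$ left subtrees. So (a), (b), H\"older's inequality and Lemma \ref{transfer} give
\[
\E_n\Big|\sum_{k\le n}\Delta_k-\sum_{r<k\le n}\Delta''_k\Big|=o(\sqrt n).
\]
Now read the indices modulo $n$, and let $\Xi:=\sum_{k=1}^n\Delta''_k$ be the full cyclic sum. The $r$ added terms contribute at most the largest modulus of a sum of $r$ cyclically consecutive terms. This maximum is rotation invariant. By Fact \ref{cyc} and the inequalities of Doob and Burkholder, its fourth moment is $\lesssim(n/r)r^2=o(n^2)$. It is therefore enough to study $\Xi$ under the bridge law.

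For i.i.d.\ marks, $(\Delta''_k,\xi_k-1)$ are martingale differences with bounded fourth moments. Their conditional covariance matrices are stationary, $r$-dependent and bounded in $L^2$. As $r=o(n)$, the averages of these matrices converge in probability to $\mathrm{diag}(s^2,\sigma^2)$, by (c). Let $m:=\lfloor(1-\varepsilon)n\rfloor$. By the martingale central limit theorem \cite[Chapter 3]{HH}, $n^{-1/2}(\sum_{r<k\le m}\Delta''_k,W_m)$ converges to a pair of independent Gaussian variables.

By the local limit theorem, the bridge density of the first $m$ marks is, up to a uniform $o(1)$, a bounded continuous function of $W_m/\sqrt n$. Hence $n^{-1/2}\sum_{r<k\le m}\Delta''_k$ converges to $\mathsf N(0,(1-\varepsilon)s^2)$ under the bridge law too. By Fact \ref{cyc}, the rest of $\Xi$ has second moment $\lesssim\varepsilon n+r$. We conclude by letting $\varepsilon\to0$.
\end{proof}

\subsection{Estimates along the spine}

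We shall use the Burkholder--Rosenthal inequality \cite[Chapter 2]{HH} in the following form. Suppose that martingale differences satisfy $|\Delta_t|\le(1+\xi_t)^2a_t$, where $a_t$ is predictable and the $\xi_t$ are independent of the past with bounded moments of all orders. Then for $p\ge2$,
\begin{equation}\label{BR}
\Big\|\sum_t\Delta_t\Big\|_p\lesssim\Big\|\Big(\sum_ta_t^2\Big)^{1/2}\Big\|_p.
\end{equation}

Under $\PP^\ell$, the \emph{completed tree} is obtained from the levels $1,\dots,\ell$ by attaching independent BRWs to the right children. For a ball $B$, let $\mathtt{vol}_{j,\ell}(B)$ be the number of its vertices that lie in $B$ and belong to the levels in $(j,\ell]$. Let $\mathtt{sp}_{j,\ell}(B)$ be the number of spine vertices among them.

\begin{lemma}\label{vol}
For integers $p\ge1$ and $0\le j<\ell\le\infty$, and for any ball $B$ of radius $r\ge1$,
\[
\E^\infty\big[(r^{-4}\mathtt{vol}_{j,\ell}(B))^p+(r^{-2}\mathtt{sp}_{j,\ell}(B))^p\big]\lesssim\min(1,\ell/r^2,r^2/j).
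\]
The number of vertices of a single unconditioned BRW in $B$ has $p$-th moment $\lesssim r^{4p-2}$.
\end{lemma}

\begin{proof}
Let $y$ be the center of $B$ and $\chi(x):=(r/(r+|x-y|))^{d-2}$. Let $m_p(x)$ be the $p$-th moment of the number of vertices in $B$ for a BRW started at $x$. We claim that $m_p\lesssim r^{4p-2}\chi$. For $p=1$ this holds because $m_1=G_\theta*1_B$. For $p\ge2$, decompose at the first generation and use induction. The terms in which at least two subtrees appear, or in which the root appears, are $\lesssim r^{4p-4}\chi^2$. So $m_p\lesssim r^{4p-4}G_\theta*\chi^2\lesssim r^{4p-2}\chi$, as $2d-4>d$.

Given $(S_i)$, the levels are independent, and level $i$ contributes a variable with $p$-th moment $\lesssim r^{4p-2}\chi(S_i)$. With $\Theta:=r^{-2}\sum_{j<i\le\ell}\chi(S_i)$, the expectation in the lemma is thus $\lesssim\sum_{k=1}^p\E\Theta^k$. Since $G_\theta*\chi\lesssim r^2$, the Markov property gives $\E\Theta^k\lesssim\E\Theta$. Finally, $\E\chi(S_i)\lesssim\min(1,r^4/i^2)$.
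\end{proof}

Put $\lambda_{j,\ell}:=\log\frac{1+\ell}{1+j}$. Summing over dyadic shells, we get under $\PP^\infty$ that for $\varepsilon>0$,
\begin{gather}
\sum_v\jp{V(v)}^{-4-\varepsilon}+\sum_i\jp{S_i}^{-2-\varepsilon}=O_*(1),\label{sum1}\\
\sum_{v\text{ in levels }(j,\ell]}\jp{V(v)}^{-4}+\sum_{j<i\le\ell}\jp{S_i}^{-2}=O_*(1+\lambda_{j,\ell}),\label{sum2}
\end{gather}
where $v$ runs over the completed tree.

For a function $\phi$ on $\Z^d$, define the following sums over the levels in $(j,\ell]$:
\[
Z^+_{j,\ell}(\phi):=\sum_{y\text{ right child}}\phi(V(y)),\qquad
Z^-_{j,\ell}(\phi):=\sum_{y\text{ left child}}\phi(V(y))+\sum_{v\text{ in a left subtree}}(D_v,\phi).
\]
Here $D_v$ is the measure $D_t$ of the vertex $v=v_t$. We call the last sum the \emph{left martingale}. It is a martingale if we first reveal the spine and its children, and then explore the left subtrees one vertex at a time. Put $Z_\ell:=Z^+_{0,\ell}+Z^-_{0,\ell}$. By \eqref{M}, with $v_k$ at the origin,
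\begin{equation}\label{ZM}
Z^-_{j,\ell}(\phi)=\sum_{v\text{ in a left subtree}}L\phi(V(v)),\qquad (M_{k-1},\phi)=Z_\ell(\phi)+\phi(0)+\sum_{i=1}^\ell L\phi(S_i).
\end{equation}
For bounded $\phi$, let
\[
[\phi]_n:=\sum_{r\text{ dyadic},\ 1\le r\le n^{1/4}}r^2\sup_{\jp x\ge r}|\phi(x)|,\qquad J(\phi):=\sum_{k\le N}(D_k,\phi*M_{k-1}).
\]

\begin{lemma}\label{crude}
Under $\PP^\ell$, both $Z_\ell(\phi)1_{\{k\le n\}}$ and $(M_{k-1},\phi)1_{\{k\le n\}}$ are $O_*((1+\ell/\sqrt n)[\phi]_n)$. Moreover, $\E_n|J(\phi)|\lesssim\sqrt n\,[\phi]_n$.
\end{lemma}

\begin{proof}
Let $a_r:=\sup_{\jp x\ge r}|\phi(x)|$. The function $\phi$ and its translates by one step are bounded by $\sum_{r\le n^{1/4}}a_r1_{\{|x|\le Cr\}}+C[\phi]_n/\sqrt n$. By Lemma \ref{vol}, the sums over the spine and its children are $O_*(\sum_rr^2a_r+\ell[\phi]_n/\sqrt n)$. On $\{k\le n\}$ the left martingale has at most $n$ steps. Stopped after $n$ steps, it is $O_*(\sum_rr^2a_r+[\phi]_n)$ by \eqref{BR} and Lemma \ref{vol}. The bound on $J$ follows from Lemma \ref{transfer}, since a bounded translation of $\phi$ changes $[\phi]_n$ by a bounded factor.
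\end{proof}

Kernels of degree $-2$ require a finer estimate. Let $K$ be smooth away from $0$ and homogeneous of degree $-2$. There is a solution $\psi$ of $-\frac12\nabla\cdot\Sigma\nabla\psi=K$ on $\mathbb R^d\setminus\{0\}$ which is the sum of $-2\,\E K(\zeta)\log|x|$ and of a smooth homogeneous function of degree $0$. To see this, reduce to $\Sigma=\mathrm{Id}$, let the logarithm account for the spherical mean of $K$, and solve Poisson's equation on the sphere for the remainder. Put
\[
m_K:=\frac{\sigma^2}2\E K(\zeta),\qquad v_K:=\E[\nabla\psi(\zeta)\cdot\Sigma\nabla\psi(\zeta)]+\frac12\E[K(\zeta)^2].
\]

\begin{lemma}\label{log}
Suppose that $\phi(x)=K(x)+O(|x|^{-5/2})$. For $0\le j\le\ell<\infty$,
\[
Z^\pm_{j,\ell}(\phi)=m_K\lambda_{j,\ell}+O_*\big((1+\lambda_{j,\ell})^{1/2}\big),\qquad \E^\ell Z^\pm_{j,\ell}(\phi)=m_K\lambda_{j,\ell}+O(1).
\]
Moreover, $\mathrm{Var}\,Z_\ell(\phi)=(\sigma^4v_K+o(1))\log\ell$ as $\ell\to\infty$.
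\end{lemma}

\begin{proof}
Modify $K$ and $\psi$ near the origin to make them smooth. By \eqref{sum1}, and by \eqref{BR} applied to the centered numbers of children, the sum of $\phi$ over the left children, or over the right children, is $\frac{\sigma^2}2\sum_{j<i\le\ell}K(S_i)+O_*(1)$. Taylor's formula gives $L\psi=K+O(\jp x^{-3})$. Hence
\[
\sum_{j<i\le\ell}K(S_i)=\psi(S_j)-\psi(S_\ell)+\sum_{j<i\le\ell}\big(\psi(S_i)-P\psi(S_{i-1})\big)+O_*(1).
\]
Here $\psi(S_j)-\psi(S_\ell)=\E K(\zeta)\lambda_{j,\ell}+O_*(1)$, because $\log(\jp{S_i}/\sqrt{1+i})=O_*(1)$. The remaining sum is a martingale with increments $O(\jp{S_{i-1}}^{-1})$. The increments of the left martingale are $O((1+\xi_v)\jp{V(v)}^{-2})$, where $\xi_v$ is the number of children of $v$. So \eqref{BR} and \eqref{sum2} give the first two assertions.

Now let $j=0$. The two martingales are orthogonal. The variance of the spine martingale is
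\[
\sum_{i\le\ell}\E[\nabla\psi\cdot\Sigma\nabla\psi(S_i)]+O(1)=\big(\E[\nabla\psi\cdot\Sigma\nabla\psi(\zeta)]+o(1)\big)\log\ell,
\]
and this martingale enters $Z_\ell$ with coefficient $\sigma^2$. An increment of the left martingale at $x$ has variance $\sigma^2K(x)^2+O(\jp x^{-9/2})$. The left subtrees contain on average $\frac{\sigma^2}2\min(t-1,\ell)$ vertices at graph distance $t$ from $\varnothing_0$, each located as $S_t$. As $t^2\E K(S_t)^2\to\E K(\zeta)^2$, the left martingale has variance $(\frac{\sigma^4}2\E K(\zeta)^2+o(1))\log\ell$.
\end{proof}

\section{The renormalized energy: proof of Theorem \ref{t2}}\label{s3}

Write $\En(\phi):=(O_N,\phi*O_N)$, so that $\En=\En(G)$. We denote by $O_1(b)$ a variable whose norm in $L^1(\PP_n)$ is $\lesssim b$. Let $\phi$ be even and bounded. Since $M_N=LO_N$, expanding $(M_N,\phi*M_N)$ gives
\[
\En(L^2\phi)=\phi(0)+2J(\phi)+\sum_{k\le N}(D_k,\phi*D_k).
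\]
The $k$-th term of the last sum depends only on $\omega_k$, and its mean is $\nu(\phi):=\phi(0)+(\sigma^2-1)P^2\phi(0)$. By Lemma \ref{transfer},
\begin{equation}\label{ito}
\En(L^2\phi)=n\nu(\phi)+2J(\phi)+O_1(\sqrt n\,\|\phi\|_\infty).
\end{equation}

\subsection{Convergence}

Let $d\in\{6,7\}$ and $\phi_m:=\sum_{s<m}P^sG_2$, so that $L^2\phi_m=G-P^mG$. By \eqref{heat},
\[
\phi_m(x)\lesssim\begin{cases}\min(\jp x^{-1},m\jp x^{-3}),&d=7,\\ \log(1+m\jp x^{-2}),&d=6,\end{cases}
\qquad\quad \nu(P^sG_2)\sim\frac{2d\sigma^2a}{d-4}\,s^{2-d/2}.
\]
Define $\mathfrak e_n:=n\nu(G_3)$ if $d=7$, and $\mathfrak e_n:=n\nu(\phi_{\lceil\sqrt n\rceil})$ if $d=6$. Fix $\delta\in(0,1)$ and take $m:=\lceil\delta\sqrt n\rceil$. The estimates above give, for large $n$,
\[
[\phi_m]_n\lesssim\sqrt\delta\,n^{(8-d)/4},\qquad n^{-(10-d)/4}\big(\mathfrak e_n-n\nu(\phi_m)\big)\to d\,c_d(\delta).
\]
Let $\mathcal X_n:=n^{-(10-d)/4}(\En-\mathfrak e_n)$ and $\mathcal X_n^\delta:=n^{-(10-d)/4}\En(P^mG)-d\,c_d(\delta)$. By \eqref{ito} and Lemma \ref{crude},
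\begin{equation}\label{appr}
\limsup_{n\to\infty}\E_n|\mathcal X_n-\mathcal X_n^\delta|\lesssim\sqrt\delta.
\end{equation}
Let $\gamma^\delta$ be the bracket in \eqref{gamma}. By \eqref{heat} and \eqref{ise}, the variables $\mathcal X_n^\delta$ are bounded uniformly in $n$ and converge in law to $d\gamma^\delta$, jointly for finitely many values of $\delta$. So \eqref{appr} gives $\E|\gamma^\delta-\gamma^{\delta'}|\lesssim\sqrt\delta+\sqrt{\delta'}$, and the limit \eqref{gamma} exists in $L^1$. The uniform integrability of $\mathcal X_n$ and its convergence to $d\gamma_d$ follow from \eqref{appr} as well.

\subsection{The upper tail: proof of (\ref{tail})}

Fix a large constant $C_0$. Call a spatial tree of size $m$ \emph{regular} if it has height at most $C_0\sqrt m$, spatial radius at most $C_0m^{1/4}$ and at least $p_0m/2$ leaves, and if $\mathcal X_m\ge-C_0$. The height is of order $\sqrt m$ by \cite{ADJ}, and the proportion of leaves tends to $p_0$. So for large $m$, a tree is regular with $\PP_m$-probability at least $1/2$.

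Fix $k$ and let $n$ be large. Choose admissible sizes $m_1,\dots,m_k\in[\frac n{k+1}-\frac n{k^3},\frac n{k+1}]$ and put $m_0:=n-\sum_{i\ge1}(m_i-1)$. Then $m_0$ is admissible and lies in $[\frac n{k+1},\frac{2n}k]$. Take regular trees $t_0,\dots,t_k$ of these sizes, and graft $t_1,\dots,t_k$ on $k$ distinct leaves of $t_0$. The resulting tree $t$ has size $n$ and spatial radius $\lesssim(n/k)^{1/4}$. Counting the pairs of vertices in different grafted trees,
\[
\En(t)\ge\sum_{i=0}^k\En(t_i)-kG(0)+c\,n^2(n/k)^{(2-d)/4}.
\]
We have $\sum_i\mathfrak e_{m_i}\ge\mathfrak e_n-Cn\log k$ if $d=6$, and $\sum_i\mathfrak e_{m_i}=\mathfrak e_n+O(k)$ if $d=7$. By regularity, and for large $k$,
\[
\mathcal X_n(t)\ge ck^{(d-2)/4}-Ck^{(d-6)/4}-C\log k\ge c'k^{(d-2)/4}.
\]

It remains to bound the probability of such trees from below. We have $\PP(t)\ge\prod_i\PP(t_i)$. There are at least $(cn/k^3)^k$ choices of sizes and $(cn/k)^k$ choices of leaves, and the regular trees of size $m_i$ have total probability at least $cn^{-3/2}$. In $t$, each generation has at most $2(k+1)$ vertices with $n/(2k+2)$ descendants or more, and the height is $\lesssim\sqrt n$. So each $t$ is obtained in at most $(Ck\sqrt n)^k$ ways. Altogether,
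\[
\PP_n(\mathcal X_n\ge c'k^{(d-2)/4})\ge k^{-Ck}\,n^{3/2}\,n^{2k}\,n^{-3(k+1)/2}\,n^{-k/2}=k^{-Ck}.
\]
Letting $n\to\infty$ proves \eqref{tail}. Since $(d-2)/4\ge1$, this tail is heavier than that of any Gaussian or constant variable. \hfill$\Box$

\section{Proof of Theorem \ref{t1} by admitting Proposition \ref{key}}\label{s4}

\subsection{A martingale for the capacity}

Let $d\ge7$. For $\Gamma\subset\Z^d$, put
\[
u(x):=\PP((x+R)\cap\Gamma\ne\emptyset),\qquad U(x):=\sum_{y\in\Gamma}G_\theta(y-x).
\]
Then $u\le U$, $1_\Gamma\le U^2$, and $U(x+z)\lesssim U(x)$ for bounded $z$. By \eqref{Q2},
\begin{equation}\label{U}
\int1_{\{y\in\Gamma\}}U(x)\,dQ\le2G_2(x-y),\qquad\int U(x)U(y)\,dQ\le2G_3(x-y).
\end{equation}
For a vertex at $x$ with mark $(\xi;X_1,\dots,X_\xi)$ and associated measure $D$, let
\[
b:=1-1_{\{x\notin\Gamma\}}\prod_{i\le\xi}(1-u(x+X_i)),\qquad\beta:=b-\sum_{i\le\xi}u(x+X_i).
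\]
Averaging over the mark gives $\E b=u(x)$ and $\E\beta=Lu(x)$. Moreover,
\begin{gather}
b-u(x)=\beta-Lu(x)+(D,u),\label{b1}\\
b+u(x)\lesssim(1+\xi)U(x),\qquad|\beta|+|Lu(x)|\lesssim(1+\xi)^2U(x)^2.\label{b2}
\end{gather}
The last bound is Bonferroni's inequality if $x\notin\Gamma$, and follows from $U(x)\ge1$ otherwise. Define
\[
\mu:=\int Lu(0)\,dQ,\qquad\Phi_k:=\int\big[\PP(R\cap\Gamma\ne\emptyset\,|\,\F_k)-(Y_k,u)\big]dQ.
\]
The integrals converge by Bonferroni's inequality and \eqref{U}. The same bounds justify Fubini's theorem and give $\mu=\E[\cp(R)-\sum_i\cp(R^{(i)})]$. We have $\Phi_0=0$, and $\Phi_N=\cp(R)$ by \eqref{Q1}.

Consider the $k$-th step, with $x=V_k$. Let $I$ be the probability, given the history, that the BRW outside the subtree of $v_k$ hits $\Gamma$. Explicitly, $I=1$ if an explored vertex lies in $\Gamma$. Otherwise $1-I=\prod_y(1-u(V(y)))$, where $y$ runs over the pending vertices other than $v_k$. The conditional hitting probability increases by $(1-I)(b-u(x))$ during this step. Using \eqref{b1} and the translation invariance of $Q$, we find that $\Phi_k-\Phi_{k-1}=\mu+\Delta_k$, with
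\begin{align}
\Delta&=\int\big[\beta-Lu(x)-I\,(b-u(x))\big]dQ\label{D1}\\
&=\int(1-I)(\beta-Lu(x))\,dQ-(D,H),\qquad H(z):=\int I\,u(z)\,dQ.\label{D2}
\end{align}
The variable $\Delta$ has conditional mean zero given the history, and
\begin{equation}\label{main}
\cp(R)-\mu N=\sum_{k\le N}\Delta_k.
\end{equation}
By \eqref{U} and \eqref{b2}, the first integral in \eqref{D2} is $O((1+\xi)^2)$. The next proposition describes the other term. Let
\[
\kappa(x):=\int u(0)u(x)\,dQ.
\]

\begin{proposition}\label{key}
Let $d\in\{7,8\}$.

(i) We have $\kappa(x)=2\mu^2G_3(x)+O(\jp x^{11/2-d})$.

(ii) Under $\PP^\ell$, uniformly in $\ell$ and in $z\in\{0\}\cup\mathrm{supp}\,\theta$,
\[
\big(H(z)-Z_\ell(\kappa(\cdot-z))\big)1_{\{k\le n\}}=\begin{cases}O_*(1),&d=8,\\O_*(n^{1/8}),&d=7.\end{cases}
\]
\end{proposition}

We also record a lower bound. As $d-2>4$, Lemma \ref{typ} and \eqref{sum1} give $\E_n\En\lesssim n$. By the Cauchy--Schwarz inequality, $n^2=(O_n,Ge_{R_n})^2\le\En\,\cp(R_n)$. Hence
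\begin{equation}\label{low}
\E\,\cp(R_n)\ge cn,\qquad\text{and so}\qquad\int u(0)\,dQ=\E\,\cp(R)=\infty.
\end{equation}
The convergences proved below do not use the sign of $\mu$, and they imply that $\cp(R_n)/n\to\mu$ in probability. So $\mu>0$ by \eqref{low}.

\subsection{Dimensions $d\ge9$}

Under $\PP^\infty$, let $I^{(\ell)}$ and $\Delta^{(\ell)}$ be the variables $I$ and $\Delta$ computed from the first $\ell$ levels. Then $I^{(\ell)}$ increases to a limit $I^{(\infty)}$. This limit is at most the conditional mean number of vertices of the completed tree in $\Gamma$. By \eqref{U}, and by \eqref{sum1} with $d-4>4$, we get $\int I^{(\infty)}U(0)\,dQ=O_*(1)$. By \eqref{D1}, \eqref{b2} and dominated convergence, $\Delta^{(\ell)}$ converges in every $L^p$ to the variable $\Delta^{(\infty)}$ defined from $I^{(\infty)}$. Put
\[
c_*:=\sigma^{-2}\E^\infty[\Delta^{(\infty)}(\xi-1)],\qquad s_d^2:=\E^\infty\big[(\Delta^{(\infty)}-c_*(\xi-1))^2\big].
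\]
Lemma \ref{clt} applies to $\Delta-c_*(\xi-1)$, with $\Delta'=\Delta^{(j)}-c_*(\xi-1)$. Since $\sum_{k\le N}(\xi_k-1)=-1$, \eqref{main} gives the central limit theorem.

Suppose that $s_d=0$. On $\{\xi=0\}$ we then have $\Delta^{(\infty)}=-c_*$, whereas \eqref{D2} gives $\Delta^{(\infty)}=PH(0)+O(1)$. As $\xi$ is independent of the history, $PH(0)$ would be almost surely bounded. However, the spine covers any given finite set $A$ with positive probability, and in that case
\[
PH(0)\ge\int1_{\{\Gamma\cap A\ne\emptyset\}}Pu(0)\,dQ.
\]
By \eqref{low}, the right-hand side tends to infinity as $A\uparrow\Z^8{}^{\phantom{d}}\!\!\!\times\Z^{d-8}=\Z^d$. Hence $s_d>0$.

\subsection{Dimension $8$}

By Proposition \ref{key}(i) and \eqref{green}, $\kappa=K+O(|x|^{-5/2})$ with $K:=16\mu^2\,g*g_\Sigma*g_\Sigma$, which has degree $-2$. In particular, $[\kappa(\cdot-z)-\kappa]_n\lesssim1$ for bounded $z$. By \eqref{D2}, Proposition \ref{key}(ii) and Lemma \ref{crude}, on $\{k\le n\}$,
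\[
\Delta=-(\xi-1)Z_\ell(\kappa)+O_*(1+\ell/\sqrt n).
\]
Here the error is in fact $O_*(1)$. Indeed, $Z_\ell(\kappa(\cdot-z)-\kappa)=O_*(1)$ follows directly from \eqref{BR} and \eqref{sum1}. We apply Lemma \ref{clt} to
\[
\widetilde\Delta:=\frac{\Delta+(\xi-1)m_K\log n}{\sqrt{\log n}},\qquad\Delta':=-\frac{(\xi-1)(Z_j(\kappa)-2m_K\lambda_{0,j})}{\sqrt{\log n}}.
\]
Condition (a) follows from Lemma \ref{log}. When $\ell\asymp\sqrt n$, we have $\lambda_{j,\ell}\lesssim\log\log n$ and $2\lambda_{0,\ell}=\log n+O(1)$. So on $\{k\le n\}$ the same lemma gives $\widetilde\Delta-\Delta'=O_*((\log\log n/\log n)^{1/2})$, which is (b). It also gives (c), with
\begin{equation}\label{s8}
s_8^2=\tfrac12\sigma^6v_K,
\end{equation}
which is positive since $\mu>0$. Finally, $\sqrt{\log n}\sum_k\widetilde\Delta_k=\cp(R_n)-\mu n-m_K\log n$ by \eqref{main}. This proves the case $d=8$.

If $\Sigma=\vartheta\,\mathrm{Id}$, then $g*g*g=|x|^{-2}/(16\pi^4)$. So $K=A|x|^{-2}$ with $A=\mu^2\pi^{-4}\vartheta^{-2}$, and $\psi=-\frac A{3\vartheta}\log|x|$. From $\E|\zeta|^{-2}=\frac1{6\vartheta}$ and $\E|\zeta|^{-4}=\frac1{24\vartheta^2}$, we get $v_K=(\frac1{54}+\frac1{48})A^2\vartheta^{-2}$. This is the value announced in the introduction.

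\subsection{Dimension $7$}

By Proposition \ref{key}(i), $[\kappa-2\mu^2G_3]_n\lesssim n^{1/8}$. By \eqref{ZM} and \eqref{sum1}, $G_3*M_{k-1}(z)=Z_\ell(G_3(\cdot-z))+O_*(1)$ for bounded $z$, because $LG_3=G_2\lesssim\jp\cdot^{-3}$. Therefore \eqref{D2}, Proposition \ref{key}(ii) and Lemma \ref{crude} give, on $\{k\le n\}$,
\[
\Delta+2\mu^2(D,G_3*M_{k-1})=O_*\big(n^{1/8}(1+\ell/\sqrt n)\big).
\]
The left-hand side has conditional mean zero. By \eqref{main}, Lemma \ref{transfer} and \eqref{ito},
\[
\cp(R_n)-\mu n=-2\mu^2J(G_3)+O_1(n^{5/8})=-\mu^2(\En-\mathfrak e_n)+O_1(n^{5/8}).
\]
The case $d=7$ now follows from Theorem \ref{t2}.

\subsection{Dimension $6$}

Put $\lambda:=\log n$, $\alpha:=3\sigma^2a\lambda$ and $m:=\lfloor n\lambda^{-20}\rfloor$. The subtree of a vertex consists of this vertex and all its descendants. A \emph{block} is a subtree that is maximal among those with at most $m$ vertices. The blocks $B_i$ are disjoint.

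For a vertex $v$, split the potential as $GO_n(V(v))=\Pi(v)+\Pi'(v)$, where $\Pi(v)$ is the contribution of the block of $v$. We set $\Pi(v)=0$ if $v$ is in no block. Call $v$ \emph{good} if
\[
|\Pi(v)-\alpha|\le\alpha^{3/5}\qquad\text{and}\qquad\Pi'(v)\le\alpha^{1/5},
\]
and \emph{bad} otherwise. Let $\mathfrak B:=\sum_{v\text{ bad}}GO_n(V(v))$. As $G(0)\ge1$, the number of bad vertices is at most $\mathfrak B$.

\begin{lemma}\label{bad}
We have $\E_n\mathfrak B\lesssim n\lambda^{-9}$.
\end{lemma}

\begin{proof}
Let $v$ be a uniform vertex under $\PP_n$, and $\ell$ its height. Its potential comes from four parts: its own subtree, the spine, the left subtrees and the right subtrees. The right subtrees are handled as the left ones, by mirror symmetry.

For the subtree $\T_v$ of $v$ and any $F\ge0$, the cycle lemma gives
\[
\E_nF(\T_v)=\sum_{k\le n}\E[F(\T);N=k]\,\frac{\PP(W_{n-k}=0)}{\PP(W_n=-1)}\lesssim\|F(\T)\|_3.
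\]
The inequality is H\"older's, since the ratio is $\lesssim(n/(n-k+1))^{1/2}$. With the last assertion of Lemma \ref{vol}, this shows that the contribution of $\T_v$ has bounded moments of all orders. It also shows that $\PP_n(\#\T_v>m/4)\lesssim m^{-1/6}$. The contribution of the spine has bounded moments by Lemma \ref{typ} and \eqref{sum1}.

Let $j:=\lfloor\sqrt n\lambda^{-50}\rfloor$. By Lemma \ref{typ} and the bound \eqref{tau} with $r=m/4$, outside an event of probability $O(\lambda^{-20})$ we have $\ell\ge j$ and the subtree of $\varnothing_j$ has at most $m$ vertices. This subtree is then contained in the block of $v$.

By \eqref{ZM}, the left subtrees contribute $Z^-_{0,j}(G_2)+Z^-_{j,\ell}(G_2)$. Lemma \ref{log} applies to $G_2$ with $K=6g*g_\Sigma$, for which $\E K(\zeta)=6a$ and $m_K=3\sigma^2a$. So under $\PP^\ell$, for $\ell\ge j$,
\[
Z^-_{0,j}(G_2)=\alpha/2+O_*(\sqrt\lambda),\qquad Z^-_{j,\ell}(G_2)=O_*(\log\lambda+\ell/\sqrt n).
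\]
Lemma \ref{typ} and Markov's inequality with a high moment now give $\PP_n(v\text{ is bad})\lesssim\lambda^{-20}$. In the same way, $\E_n[GO_n(V(v))^2]\lesssim\lambda^2$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

The next lemma is deterministic.

\begin{lemma}\label{det}
For large $n$, with $X:=\sum_v\Pi'(v)$,
\[
\cp(R_n)=\sum_i\cp(V(B_i))-\alpha^{-2}X+O(n\alpha^{-11/5}+\mathfrak B).
\]
\end{lemma}

\begin{proof}
Let $\varepsilon:=\alpha^{-2/5}$. Let $O^i$ be the occupation measure of $B_i$, let $\widehat O^i$ be that of its good vertices, and let $A_i$ be the support of $\widehat O^i$. On $A_i$ we have $GO^i\ge(1-\varepsilon)\alpha$ and $G\widehat O^i\le(1+\varepsilon)\alpha$. Write $e_i:=e_{A_i}$. By the maximum principle,
\begin{equation}\label{max}
\frac{G\widehat O^i}{(1+\varepsilon)\alpha}\le Ge_i\le\frac{GO^i}{(1-\varepsilon)\alpha}\qquad\text{on all of }\Z^6.
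\end{equation}
Let $A:=\bigcup_iA_i$, $e_*:=\sum_ie_i$ and $Y:=\sum_{i\ne i'}(e_i,Ge_{i'})$. By \eqref{max} and the bound on $\Pi'$, we have $1\le Ge_*\le1+\varepsilon$ on $A$. The measure $e_*-e_A$ is nonnegative, because escape probabilities decrease with the set. Since $Ge_A=1$ on $A$ and $Ge_i=1$ on $A_i$,
\[
(e_*-e_A,Ge_*)=(e_*,Ge_*)-(Ge_A,e_*)=Y.
\]
Hence the total mass of $e_*-e_A$, which is $\sum_i\cp(A_i)-\cp(A)$, equals $(1+O(\varepsilon))Y$.

Applying \eqref{max} twice and using the symmetry of $G$,
\[
\frac{X-2\mathfrak B}{(1+\varepsilon)^2\alpha^2}\le Y\le\frac X{(1-\varepsilon)^2\alpha^2}.
\]
Moreover, $X\le n\alpha^{1/5}+\mathfrak B$. Finally, putting back the bad vertices changes $\cp(A)$ and $\sum_i\cp(A_i)$ by at most $\mathfrak B$.
\end{proof}

If $v_k$ belongs to a block $B$, let
\[
y_k:=\frac{\cp(V(B))}{\#B}+\alpha^{-2}\min(\Pi(v_k),2\alpha).
\]
Otherwise let $y_k:=0$. Then $0\le y_k\le2$ for large $n$. Since $X=\En-\sum_v\Pi(v)$, Lemma \ref{det} becomes
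\[
\cp(R_n)=\sum_{k\le n}y_k-\alpha^{-2}\En+O(n\alpha^{-11/5}+\mathfrak B).
\]
The block of $v_k$ is the longest interval of at most $m$ indices that contains $k$ and whose marks code a tree. So $y_k$ is a fixed function of $\omega_{k-m},\dots,\omega_{k+m}$. The indices may be read modulo $n$: under $\PP_n$ no such interval wraps around, because $W_n-W_t\le-1$ for all $t<n$.

Let $\bar y$ be the mean of this function for i.i.d.\ marks. Cut the cyclic sum into three arcs. By Fact \ref{cyc} and $2m$-dependence, $\sum_ky_k=n\bar y+O_1(\sqrt{nm})$. With Lemma \ref{bad}, we obtain
\[
\cp(R_n)=n\bar y-\alpha^{-2}\En+O_1(n\lambda^{-11/5}).
\]
By Theorem \ref{t2}, $(\En-\E_n\En)/n\wcv6(\gamma_6-\E\gamma_6)$. Since $6\lambda^2/\alpha^2=2/(3\sigma^4a^2)$, the case $d=6$ follows. \hfill$\Box$

\section{Intersection estimates: proof of Proposition \ref{key}}\label{s5}

In this section $d\in\{7,8\}$.

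\subsection{The kernel $\kappa$: proof of (i)}

Let $R'$ be an independent copy of $R$. Then $\kappa(x)$ is the mean of $Q(\Gamma\text{ meets }R\text{ and }x+R')$.

For finite sets $A$ and $B$, a path that meets both visits them in the order $A,B$ or in the order $B,A$. If both orders occur, then it visits them in the order $A,B,A$ or $B,A,B$. By \eqref{Q1} and \eqref{Q2},
\[
0\le2(e_A,Ge_B)-Q(\Gamma\text{ meets }A\text{ and }B)\le\sum_{y\in B}(G1_A(y))^2+\sum_{y\in A}(G1_B(y))^2.
\]
A decomposition at the first generation gives
\[
\E[(GO_N)^2]=G_\theta*\big(G^2+2G\,PG_2+\sigma^2(PG_2)^2\big)\lesssim G_\theta*\jp\cdot^{1-d}.
\]
So for $A=R$ and $B=x+R'$, the mean of the error is $\lesssim G_\theta*G_\theta*\jp\cdot^{1-d}(x)\lesssim\jp x^{5-d}$. With $\bar e(y):=\E\,e_R(y)$, an even function, this shows that
\[
\kappa=2\,G*\bar e*\bar e+O(\jp x^{5-d}).
\]

Let $\rho:=L\bar e$. Then $\rho(y)=\E[e_R(y)-\sum_ie_{R^{(i)}}(y)]$, and $\bar e=G_\theta*\rho$ because $\bar e$ vanishes at infinity. For $y\ne0$,
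\[
0\le\sum_ie_{R^{(i)}}(y)-e_R(y)\le\sum_i1_{\{y\in R^{(i)}\}}\Big(G(y)+\sum_{i'\ne i}G1_{R^{(i')}}(y)\Big).
\]
Indeed, if $y$ lies in a single $R^{(i)}$, the difference is at most the probability that a SRW from $y$ hits $R\setminus R^{(i)}$. If $y$ lies in several of them, each corresponding bracket is at least $1$. Taking expectations,
\[
|\rho(y)|\lesssim G_\theta(y)G_2(y)\lesssim\jp y^{-d-1},\qquad\text{and}\qquad\sum_y\rho(y)=\mu.
\]
The same decay holds for $\rho*\rho$. Therefore
\[
G*\bar e*\bar e(x)-\mu^2G_3(x)=\sum_y\rho*\rho(y)\,\big(G_3(x-y)-G_3(x)\big).
\]
By \eqref{green}, the last factor is $O(\jp y\jp x^{5-d})$ for $|y|\le|x|/2$. These terms contribute $O(\jp x^{5-d}\log(1+\jp x))$, and the others contribute $O(\jp x^{5-d})$. This proves (i).

\subsection{Linearization: proof of (ii)}

\emph{Step 1: three-point estimates.} Let $\mathsf k(y,x):=\int1_{\{y\in\Gamma\}}U(x)U(0)\,dQ$. We claim that
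\begin{equation}\label{k}
\mathsf k(y,x)\lesssim\jp{y-x}^{4-d}\jp y^{4-d}+\jp x^{6-d}\big(\jp{y-x}+\jp y\big)^{2-d}.
\end{equation}
Expand both factors $U$ and apply \eqref{Q2} to the possible orders of the three points. The orders with $y$ in the middle give $2G_2(y-x)G_2(y)$. The others give twice the sum
\[
\sum_wG(y-w)G_\theta(w-x)G_2(w),
\]
and twice the same sum with the roles of $x$ and $0$ exchanged. Let $s:=\max(\jp{y-x},\jp y)$. The terms with $\jp{y-w}\ge s/4$ contribute $\lesssim s^{2-d}\jp x^{6-d}$. The remaining terms contribute $\lesssim s^{4-d}\jp{y-x}^{4-d}$ if $s=\jp y$, and $\lesssim s^{2-d}\jp y^{6-d}\le s^{4-d}\jp y^{4-d}$ if $s=\jp{y-x}$. This proves \eqref{k}. Summing it against $G_\theta(y-x)$ gives
\begin{equation}\label{UUU}
\int U(x)^2U(0)\,dQ\lesssim\jp x^{4-d}.
\end{equation}

\emph{Step 2: summation over the tree.} Under $\PP^\infty$, let
\[
\Lambda:=1+\sup_{y\in\Z^d,\ r\text{ dyadic}}\frac{\mathtt{vol}_{0,\infty}(B(y,r))}{r^4(r+\jp y)^{1/8}},
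\]
where $B(y,r)$ is the ball of center $y$ and radius $r\ge1$. Lemma \ref{vol} and a union bound with a high moment show that $\Lambda=O_*(1)$.

We sum \eqref{k} over the completed tree. For the first term, the dyadic shells around $0$ or $x$ with radius $s\le\jp x/2$ contribute $\lesssim\Lambda\jp x^{4-d+1/8}s^{8-d}$ each. The rest is covered by shells around $0$ with radius $s\gtrsim\jp x$, which contribute $\lesssim\Lambda s^{12-2d+1/8}$ each. The second term contributes $\lesssim\Lambda\jp x^{6-d}\sum_{s\gtrsim\jp x}s^{6-d+1/8}$. Hence
\begin{equation}\label{Lam}
\sum_v\mathsf k(V(v),x)\lesssim\Lambda\jp x^{-\varsigma},\qquad\varsigma:=2d-12-\tfrac14.
\end{equation}
Thus $\varsigma=7/4$ if $d=7$ and $\varsigma=15/4$ if $d=8$. In both cases $\varsigma\le d-4$.

\emph{Step 3: exploring the left subtrees.} We work under $\PP^\ell$, and may assume that $\ell\le n$. Let $\mathscr G_0$ be generated by the spine, its children and their positions. Let $\mathscr G_t$ contain in addition the first $t$ marks of the left subtrees. This exploration ends at a stopping time $\tau$, and $\tau\le n$ on $\{k\le n\}$.

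Let $I_t$ be the probability, given $\mathscr G_t$, that the completed tree hits $\Gamma$. Then $I_\tau=I$. We bound $I_t$ by the conditional mean number of vertices in $\Gamma$. With $\Lambda_t:=\E^\infty[\Lambda|\mathscr G_t]$, \eqref{UUU} and \eqref{Lam} give
\begin{equation}\label{IUU}
\int\big[U(x)^2+I_tU(x)\big]U(0)\,dQ\lesssim\Lambda_t\jp x^{-\varsigma}.
\end{equation}
By Doob's inequality, $\sup_t\Lambda_t=O_*(1)$.

Let $Z^{(t)}(\phi)$ be defined as $Z_\ell(\phi)$, but with only the first $t$ terms of the left martingale. Put
\[
E_t:=\int\big[I_t-Z^{(t)}(u)\big]u(z)\,dQ.
\]
This is a martingale up to time $\tau$, and $E_\tau=H(z)-Z_\ell(\kappa(\cdot-z))$.

Suppose that the vertex explored at step $t$ is at $x_t$ and has $\xi_t$ children. Then $I_t-I_{t-1}=(1-I')(b-u(x_t))$, where $I'\le I_{t-1}$ is the conditional probability that $\Gamma$ is hit outside the subtree of this vertex. By \eqref{b1}, the increment of $I_t-Z^{(t)}(u)$ is
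\[
\beta-Lu(x_t)-I'(b-u(x_t)).
\]
Since $u(z)\lesssim U(0)$, \eqref{b2} and \eqref{IUU} give $|E_t-E_{t-1}|\lesssim(1+\xi_t)^2\Lambda_{t-1}\jp{x_t}^{-\varsigma}$.

If $d=8$, then $\sum_t\jp{x_t}^{-2\varsigma}=O_*(1)$ by \eqref{sum1}. If $d=7$, we apply Lemma \ref{vol} to the shells of radius at most $n^{1/4}$, and bound the number of other terms by $n$. This gives $\sum_{t\le\min(\tau,n)}\jp{x_t}^{-2\varsigma}=O_*(n^{1/8})$. By \eqref{BR}, $E_{\min(\tau,n)}-E_0$ satisfies the bound required in (ii).

\emph{Step 4: the spine.} It remains to bound $E_0$. Define $b_i$ and $\beta_i$ as $b$ and $\beta$ for the vertex $\varnothing_i$, using only its $\widehat\xi_i$ children off the spine. Then $1-I_0=\prod_{i\le\ell}(1-b_i)$, and so
\[
I_0-Z^{(0)}(u)=\sum_{i\le\ell}\Big[\beta_i-b_i\Big(1-\prod_{i'<i}(1-b_{i'})\Big)\Big].
\]
The inner bracket lies in $[0,I_0]$. By \eqref{b2} and \eqref{IUU},
\[
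|E_0|\lesssim\Lambda_0\sum_{i\le\ell}(1+\widehat\xi_i)^2\jp{S_i}^{-\varsigma}.
\]
The $\widehat\xi_i$ are independent of $(S_i)$ and have all moments. If $d=8$, then $E_0=O_*(1)$ by \eqref{sum1}. If $d=7$, we apply Lemma \ref{vol} to the shells of radius at most $\sqrt n$, and use $\ell\le n$ for the other terms. This gives $E_0=O_*(n^{1/8})$. The proof of Proposition \ref{key}, and hence of Theorem \ref{t1}, is complete. \hfill$\Box$

\end{document}
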